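\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary*}{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bn}{\mathbf n}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\li}{li}

\begin{document}
\title{Ternary quadratic equations in prime variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a non-degenerate ternary quadratic form over $\Q$, and let
$t\ne0$. When the surface $F=t$ contains no rational line, earlier
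methods produce only almost-prime points on it. We prove that if $F$ is
isotropic, then after a suitable rational linear change of variables the
solutions of $F=t$ in primes are Zariski dense. More precisely, let $d$
be a non-square integer and write $w=u+v$. The prime solutions of
\begin{equation*}
 (w^2y-v^2x-u^2z)^2-4u^2v^2xz=4d\,(uvw)^2
\end{equation*}
are Zariski dense for a positive proportion of all pairs $(u,v)$ of
positive integers, including a pair bounded by an absolute constant.
\end{abstract}

\maketitle

\section{Introduction}

In 1938, Hua \cite{Hua} showed that every large integer congruent to $5$
modulo $24$ is a sum of five squares of primes. One may ask in the same
way for prime solutions of any equation
\begin{equation}\label{E:quadric}
 F(x_1,\dots,x_n)=t,
\end{equation}
where $F$ is a non-degenerate integral quadratic form and $t\ne0$. If $F$
is indefinite and $n\ge3$, an infinite arithmetic group acts on the
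integer solutions, and the question belongs to the programme of Bourgain,
Gamburd and Sarnak \cite{BGS} on primes in orbits. The expectation, often
called Sarnak's conjecture for quadrics, is that the prime solutions are
Zariski dense in the quadric unless an arithmetic obstruction prevents it.

The circle method confirms this when $n$ is large. Liu \cite{Liu} treated
generic forms in ten variables, Zhao \cite{Zhao} all non-degenerate forms
in nine, and Green \cite{Green} generic forms in eight. Further forms in
eight and seven variables are considered in \cite{Kow} and \cite{Seven}.
Horesh and Nevo \cite{HN} dealt with certain forms that are linear in
three of their variables.

The case $n=3$ is of a different nature, since there are then only
$O(X^{1+\epsilon})$ integer solutions of size at most $X$. Liu and Sarnak
\cite{LS} proved that if $F$ is indefinite and anisotropic, $t\det F$ is
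squarefree, and \eqref{E:quadric} has an integer solution, then it has
infinitely many in which $x_1x_2x_3$ has at most $26$ prime factors.
Refinements are due to Hong and Kontorovich \cite{HK} and to Li and Liu
\cite{LL}. If the surface contains rational lines, one can apply results on
prime values of linear polynomials along those lines, but this happens only
when $-t\det F$ is a square. In the remaining case, as far as we know, no
ternary equation \eqref{E:quadric} has been shown to have infinitely many
solutions in primes.

We prove that such equations exist. In fact every isotropic quadric surface
has a system of rational coordinates in which the conjectured density holds.

\begin{theorem}\label{T:1}
Let $F$ be a non-degenerate isotropic ternary quadratic form over $\Q$, and
let $t$ be a non-zero rational number. There is a matrix $A\in\GL_3(\Q)$ such
that the points $\mathbf x$ whose three coordinates are prime are Zariski
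dense in the surface $F(A\mathbf x)=t$.
\end{theorem}

The surfaces that arise can be written down. For positive integers $u,v$,
put $w=u+v$ and
\begin{equation}\label{E:Fuv}
 F_{u,v}(x,y,z)=\frac{(w^2y-v^2x-u^2z)^2-4u^2v^2xz}{(2uvw)^2}.
\end{equation}
This form is non-degenerate. If $d$ is not a square, then the surface
$F_{u,v}=d$ contains no rational line.

\begin{theorem}\label{T:2}
There are absolute constants $C_0,c_0>0$ with the following property. Let $d$
be a non-square integer and let $T\ge C_0$. Then for at least $c_0T^2$ pairs
$1\le u,v\le T$, the prime points are Zariski dense in the surface
$F_{u,v}=d$.
\end{theorem}

If $N\neq0$, then one of $N$ and $2N$ is not a square. The forms $F_{u,v}$ and
$\frac12F_{u,v}$ with $u,v\le C_0$ therefore give the following.

\begin{corollary*}
There is a finite set of non-degenerate rational ternary quadratic forms such
that every non-zero integer is the value of one of them at infinitely many
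triples of primes.
\end{corollary*}

These results do not settle the conjecture for a surface specified in
advance. We cannot name a successful pair $(u,v)$, just as one cannot name a
number that is infinitely often a difference of two primes. The method also
says nothing about anisotropic forms.

Both theorems come from a statement about binary quadratic forms. Fix a
non-square integer $d$, and let
\begin{equation*}
 \cV=\{[a,b,c]\in\Z^3:\ b^2-ac=d\}.
\end{equation*}
We identify $f=[a,b,c]$ with the form $f(x,y)=ax^2+2bxy+cy^2$, and we put
$|f|=\max(|a|,|b|,|c|)$. A finite set of integers is \emph{admissible} if it
omits a residue class modulo every prime.

\begin{theorem}\label{T:3}
There is an absolute constant $C$ with the following property. Let $m\ge1$,
and let $\cH$ be an admissible set with $k\ge e^{Cm}$ elements. If
$\epsilon>0$ and $X$ is large in terms of $d,\cH,\epsilon$, then there are at
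least $X^{1-\epsilon}$ forms $f\in\cV$ with $|f|\le X$ for which the numbers
$f(h,1)$, $h\in\cH$, include $m$ distinct primes.

Consequently there are distinct $h_1,\dots,h_m\in\cH$ such that the forms
$f\in\cV$ with $f(h_1,1),\dots,f(h_m,1)$ all prime are Zariski dense in the
surface $b^2-ac=d$.
\end{theorem}

The exponent $1$ is best possible, by Lemma \ref{L:basic} below. Each
$f(h,1)$ is a linear function of $a,b,c$, and any three of these functions
are linearly independent. Thus the case $m=3$ supplies coordinates on the
surface.

To prove Theorem \ref{T:3} we use the positivity argument of Goldston, Pintz
and Y{\i}ld{\i}r{\i}m \cite{GPY}, with the multidimensional weights of Maynard
\cite{May} and Tao. We show that
\begin{equation}\label{E:positivity}
 \sum_{f\in\cV}\Big(\#\{h\in\cH: f(h,1)\text{ is prime}\}-(m-1)\Big)\nu(f)>0
\end{equation}
for a non-negative weight $\nu$, which is essentially the square of a divisor
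sum. After a change of variables in $\SL_2(\Z)$, the number $f(h,1)$ becomes
the first coefficient $a$. If $a$ is prime, then $b$ is a root of a quadratic
congruence to a prime modulus. Duke, Friedlander and Iwaniec \cite{DFI} for
$d<0$, and T\'oth \cite{Toth} for $d>0$, proved that these roots are
equidistributed. Their estimates for linear and bilinear sums stop at the
exponents $1/2$ and $1/3$, which is just enough for equidistribution. For
\eqref{E:positivity} we need to save a power of $X$, and so we must pass both
exponents.

We now state the distribution estimates that we use. A \emph{test function}
is a smooth function $G$ on $\R^2$ supported in a fixed compact subset of
$(0,\infty)\times\R$. Let $\|G\|$ be the largest supremum norm of its
derivatives of order at most $3$, and put
\begin{equation*}
 G_X(f)=G\Big(\frac aX,\frac bX\Big),\qquad
 \cM(G)=\iint G(x,y)\,\frac{dx\,dy}{x}.
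\end{equation*}
A function $\Xi$ on $\Z^3$ has \emph{period $q$} if $\Xi(f)$ depends only on
$f$ modulo $q$. We regard vectors as columns and write
$(f\circ\gamma)(\mathbf x)=f(\gamma\mathbf x)$. Let $Q_1,\dots,Q_J$ represent
the finitely many $\SL_2(\Z)$-classes in $\cV$.

\begin{theorem}\label{T:4}
There are constants $\kappa_j\ge0$, depending only on $d$, with the following
property. If $G$ is a test function, $\Xi$ has period $q$, and $|\Xi|\le1$,
then
\begin{equation*}
 \sum_{f\in\cV}G_X(f)\Xi(f)
 =\frac{X\cM(G)}{|\SL_2(\Z/q\Z)|}\sum_{j=1}^J\kappa_j
   \sum_{\gamma\in\SL_2(\Z/q\Z)}\Xi(Q_j\circ\gamma)
  +O\big(\|G\|q^4X^{4/5}\big).
\end{equation*}
\end{theorem}

Estimates of this kind are well known. We include a proof, based on
Kloosterman sums as in Hooley's work \cite{Hoo}, to have the dependence on $q$
available. The next theorem concerns particular functions of much larger
period, namely
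\begin{equation}\label{E:Pdef}
 P_r(f;\lambda)=\sum_{\substack{y\bmod r\\ f(y,1)\equiv0\ (r)}}
 e\Big(\frac{\lambda y}{r}\Big).
\end{equation}

\begin{theorem}\label{T:5}
Let $G$ and $\Xi$ be as in Theorem \ref{T:4}, and put $\eta=10^{-4}$. If $r$ is
squarefree, $(r,2d\lambda)=1$ and $r\le N^{5/3}$, then
\begin{equation*}
 \sum_{f\in\cV}G_N(f)\Xi(f)P_r(f;\lambda)\ll\|G\|q^3N^{1+\epsilon}r^{-\eta}.
\end{equation*}
\end{theorem}

The proof adapts the method of Burgess \cite{Bur}, which was applied to
incomplete Kloosterman sums by Friedlander and Iwaniec \cite{FI}. Small
matrices in $\SL_2(\Z)$ take the place of additive shifts. Theorems \ref{T:4}
and \ref{T:5} lead to the estimate for primes. Let $\chi$ be the Kronecker
symbol $(4d/\cdot)$, a non-principal character modulo $4|d|$.

\begin{theorem}\label{T:6}
Let $G$ be a test function whose derivatives of order at most $9$ are $O(1)$,
and put $\delta=10^{-8}$. If $(a_0,q)=1$ and $b_0$ is any integer, then
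\begin{equation*}
 \sum_{\substack{f\in\cV,\ a\text{ \rm prime}\\ a\equiv a_0,\ b\equiv b_0\ (q)}}G_X(f)
 =\frac Xq\sum_{p\equiv a_0\ (q)}\frac{1+\chi(p)}{p}\int G\Big(\frac pX,y\Big)dy
  +O\big(q^8X^{1-\delta}\big).
\end{equation*}
\end{theorem}

We have made no attempt to optimize the numerical constants.

{\it Notation:} The letters $p$ and $\ell$ denote primes, and $X$ and $N$ are
large real numbers. We write $e(x)=e^{2\pi ix}$, and $\bar x$ is the inverse of
$x$ to the modulus indicated by the context. The number of prime factors of $r$
is $\omega(r)$, and $\|\gamma\|$ is the operator norm of a matrix $\gamma$. The
small positive number $\epsilon$ may change from line to line. Implied
constants may depend on $d$, on $\epsilon$, and on the compact set containing
the supports of the test functions. We fix a smooth compactly supported
function $\psi\ge0$ on $\R$ such that
\begin{equation}\label{E:psi}
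 \sum_{j\in\Z}\psi(\tau+j)=1\qquad(\tau\in\R).
\end{equation}

\section{Preliminary Lemmas}

We begin with some classical facts. Let $\rho(n)$ be the number of solutions
of $b^2\equiv d\pmod n$. Then $\rho(n)\ll n^\epsilon$, and
$\rho(n)=\prod_{\ell\mid n}(1+\chi(\ell))$ when $(n,2d)=1$. We write $\Aut(Q)$
for the stabilizer of a form $Q$ in $\SL_2(\Z)$.

\begin{lemma}\label{L:basic}
For $M\ge1$ there are $O(M^{1+\epsilon})$ forms $f\in\cV$ with $|b|\le M$.
Every $f\in\cV$ can be written as $Q_j\circ\gamma$ with $\gamma\in\SL_2(\Z)$
and $\|\gamma\|^2\ll|f|$. For $S\ge1$, the number of representations
$f=Q_j\circ\gamma$ with $\|\gamma\|\le S$ is $O(\log2S)$.
\end{lemma}

\begin{proof}
The first statement follows from the divisor bound, since $ac=b^2-d\ne0$. For
the others, factor $Q_j=l_1l_2$ into independent linear forms over $\mathbb C$.
Then
\begin{equation*}
 |Q_j\circ\gamma|\asymp\|l_1\circ\gamma\|\,\|l_2\circ\gamma\|,\qquad
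 \|\gamma\|\asymp\max(\|l_1\circ\gamma\|,\|l_2\circ\gamma\|).
\end{equation*}
If $d<0$, then $l_2$ is proportional to the conjugate of $l_1$, and
$\Aut(Q_j)$ is finite. If $d>0$, then $\Aut(Q_j)$ is generated by $-1$ and a
matrix that multiplies $l_1$ and $l_2$ by $\varepsilon_0$ and
$\varepsilon_0^{-1}$, where $\varepsilon_0>1$. Multiplying $\gamma$ on the left
by a power of this matrix makes the two norms comparable. In both cases the
assertions follow.
\end{proof}

The next lemma says that the zeros of the forms in $\cV$ do not concentrate on
a few points of the projective line modulo $r$. The count is in the spirit of
Sarnak and Xue \cite{SX}.

\begin{lemma}\label{L:collision}
Let $M\ge1$, and let $r$ be squarefree with $(r,2d)=1$. For
$z\in\PP^1(\Z/r\Z)$, let $\mathcal N(z)$ be the number of $f\in\cV$ with
$|f|\le M$ and $f(z)\equiv0\pmod r$. Then
\begin{equation*}
 \sum_z\mathcal N(z)\ll(Mr)^\epsilon M,\qquad
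 \sum_z\mathcal N(z)^2\ll(Mr)^\epsilon\Big(M+\frac{M^2}r\Big).
\end{equation*}
\end{lemma}

\begin{proof}
A form in $\cV$ has at most $2^{\omega(r)}$ zeros $z$. This gives the first
bound. It also reduces the second to counting the pairs $f_1,f_2$ that have a
common zero. The quantity
\begin{equation*}
 \langle f_1,f_2\rangle=a_1c_2+a_2c_1-2b_1b_2
\end{equation*}
is invariant under $\SL_2(\Z)$, and the resultant of $f_1$ and $f_2$ is
$\langle f_1,f_2\rangle^2-4d^2$. For the pairs in question,
$\langle f_1,f_2\rangle$ therefore lies in one of $2^{\omega(r)}$ residue
classes modulo $r$.

Write $f_1=Q\circ\gamma_1$ and $f_2=Q'\circ\gamma_2$, where $Q,Q'$ are among the
$Q_j$ and $\|\gamma_i\|\ll\sqrt M$. Put $\sigma=\gamma_2\gamma_1^{-1}$. Then
$\|\sigma\|\ll M$ and $\langle f_1,f_2\rangle=\langle Q,Q'\circ\sigma\rangle$.

We first count the possible $\sigma$ with $S\le\|\sigma\|<2S$. The integer
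$I=\langle Q,Q'\circ\sigma\rangle$ is $O(S^2)$, so it has
$O(r^\epsilon(1+S^2/r))$ possible values. If $Q=[A,B,C]$ and
$Q'\circ\sigma=[a,b,c]$, then $AaI=(Ab-Ba)^2-d(A^2+a^2)$, that is,
\begin{equation*}
 (2da+AI)^2-4d(Ab-Ba)^2=A^2(I^2-4d^2).
\end{equation*}
Since $d$ is not a square, this norm equation has $O(S^\epsilon)$ solutions of
size $O(S^2)$. As $A$ and $a$ are non-zero, each solution determines
$[a,b,c]$. By Lemma \ref{L:basic}, there are $O((Sr)^\epsilon(1+S^2/r))$
choices for $\sigma$.

Now fix $\sigma$. Both columns of $\gamma_1$ lie in a symmetric convex region
of the form $\{\bu:|\bu|\ll\sqrt M,\ |\sigma\bu|\ll\sqrt M\}$, which has area
$O(M/S)$. A symmetric convex region contains $O(1+\text{area})$ primitive
lattice points, and here $M/S\gg1$. Measure lengths by the norm whose unit ball
is this region. Once the longer column of $\gamma_1$ is chosen, there are at
most three choices for the other. Hence there are $O(M/S)$ choices for
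$\gamma_1$. We finish by summing $(M/S)(1+S^2/r)$ over the powers of two
$S\ll M$.
\end{proof}

For $z=(x:y)\in\PP^1(\Z/r\Z)$, define
\begin{equation}\label{E:Kdef}
 K(z)=\begin{cases}e(\lambda x\bar y/r)&\text{if }(y,r)=1,\\
 0&\text{otherwise.}\end{cases}
\end{equation}

\begin{lemma}\label{L:moment}
Let $r$ be squarefree, $(\lambda,r)=1$ and $T\ge1$. Let $\cG$ be a set of
matrices in $\SL_2(\Z)$ whose bottom rows $(\beta,\beta')$ are positive and
satisfy $T/2<\max(\beta,\beta')\le T$. Suppose that each bottom row occurs
$O(1)$ times. If $|w_g|\le1$ for $g\in\cG$, then
\begin{equation*}
 \sum_{z\in\PP^1(\Z/r\Z)}\Big|\sum_{g\in\cG}w_gK(gz)\Big|^{20}
 \ll r^\epsilon\big(rT^{20}+r^{1/2}T^{40}\big).
\end{equation*}
\end{lemma}

\begin{proof}
Expand the power as a sum over $g_1,\dots,g_{20}$. There are $O(T^{20})$ tuples
in which no bottom row occurs exactly once, and each contributes
$O(r^{1+\epsilon})$.

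For the other tuples we may suppose that the bottom row of $g_1$ occurs once.
The rows are positive and primitive, so
$D_j=\beta_1\beta_j'-\beta_j\beta_1'\ne0$ for $j\ge2$. By the Chinese Remainder
Theorem, the sum over $z$ is a product over $\ell\mid r$ of exponential sums on
$\PP^1(\F_\ell)$. The phase in each of them is a non-zero multiple of
$\sum_j\pm g_jz$, a rational function with at most $20$ poles, all simple. If
$\ell\nmid D_2\cdots D_{20}$, the pole of $g_1z$ is not cancelled, and Weil's
bound \cite[Chapter 11]{IK} shows that the sum is $O(\sqrt\ell)$. Thus the sum
over $z$ is
\begin{equation*}
 \ll r^{1/2+\epsilon}\prod_{j\ge2}(r,D_j).
\end{equation*}
Fix $g_1$. Two rows that give the same value of $D_j$ differ by a multiple of
$(\beta_1,\beta_1')$, so each value occurs $O(1)$ times. Since
$0<|D_j|\le T^2$, we have $\sum_{g_j}(r,D_j)\ll T^2r^\epsilon$. The lemma
follows.
\end{proof}

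For the main terms in the sieve we need a variant of \cite[Lemma 4.1]{Poly}.
Let $D_0>2|d|$, and put
\begin{equation}\label{E:WB}
 W=4|d|\prod_{\ell\le D_0}\ell,\qquad B=\frac{\phi(W)}W\log X.
\end{equation}
We keep $D_0$ fixed as $X\to\infty$.

\begin{lemma}\label{L:sieve}
Fix $n\ge1$. For each prime $\ell>D_0$ and each $S\subseteq\{1,\dots,n\}$, let
$g_\ell(S)\ge0$. Suppose that $g_\ell(\emptyset)=1$ and that, with absolute
implied constants,
\begin{equation}\label{E:local}
 g_\ell(\{j\})=\frac{1+\chi(\ell)}\ell+O(\ell^{-2}),\qquad
 g_\ell(S)=O(\ell^{-2})\quad(|S|\ge2).
\end{equation}
For $n$-tuples $\bn,\bn'$ of squarefree integers coprime to $W$, put
$g(\bn,\bn')=\prod_{\ell>D_0}g_\ell(\{j:\ell\mid n_jn_j'\})$. If $F_j,H_j$ are
smooth compactly supported functions on $[0,\infty)$, then
\begin{multline*}
 \sum_{\bn,\bn'}g(\bn,\bn')\prod_{j=1}^n\mu(n_j)\mu(n_j')
 F_j\Big(\frac{\log n_j}{\log X}\Big)H_j\Big(\frac{\log n_j'}{\log X}\Big)\\
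 =B^{-n}\Big(\mathfrak c\prod_{j=1}^n\int_0^\infty F_j'(t)H_j'(t)\,dt+o(1)\Big).
\end{multline*}
The constant $\mathfrak c$ does not depend on the functions $F_j,H_j$, and it
tends to $1$ as $D_0\to\infty$.
\end{lemma}

\begin{proof}
Extend $e^tF_j(t)$ to a smooth compactly supported function on $\R$. Fourier
inversion gives $F_j(t)=\int e^{-t(1+i\xi)}\hat F_j(\xi)\,d\xi$ for $t\ge0$,
where $\hat F_j$ decreases rapidly. Define $\hat H_j$ in the same way. Put
$s_j=(1+i\xi_j)/\log X$ and $s_j'=(1+i\xi_j')/\log X$. The sum is then the
integral of $\prod_j\hat F_j(\xi_j)\hat H_j(\xi_j')$ against the Euler product
\begin{equation*}
 E=\prod_{\ell>D_0}\ \sum_Sg_\ell(S)
 \prod_{j\in S}\big(\ell^{-s_j-s_j'}-\ell^{-s_j}-\ell^{-s_j'}\big).
\end{equation*}
We have $E\ll(\log X)^{O(1)}$, so we may restrict the integral to
$|\xi_j|,|\xi_j'|\le\sqrt{\log X}$.

Let $Z(s)$ be $\zeta(s)L(s,\chi)$ with the Euler factors at $\ell\le D_0$
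removed. By \eqref{E:local},
\begin{equation*}
 E=E_0\prod_{j=1}^n\frac{Z(1+s_j+s_j')}{Z(1+s_j)Z(1+s_j')},
\end{equation*}
where $E_0=\prod_{\ell>D_0}(1+O_n(\ell^{-2}))$ is continuous in the region where
all the variables have non-negative real part. In the restricted range,
$E_0=E_0(0)+o(1)$ and $Z(1+s)\sim L\phi(W)/(Ws)$, where
$L=\prod_{\ell>D_0}(1-\chi(\ell)/\ell)^{-1}$. Finally,
\begin{equation*}
 \iint\hat F_j(\xi)\hat H_j(\xi')\frac{(1+i\xi)(1+i\xi')}{2+i\xi+i\xi'}\,d\xi\,d\xi'
 =\int_0^\infty F_j'(t)H_j'(t)\,dt.
\end{equation*}
This proves the lemma with $\mathfrak c=E_0(0)L^{-n}$.
\end{proof}

We close the section by quoting three results. The first follows from the
Bombieri--Vinogradov theorem and Cauchy's inequality; see
\cite[Lemma 3.5]{HR} or \cite[Lemma 2]{GGPY}.

\begin{lemma}\label{L:BV}
Let $E^*(X,q)=\max_{2\le x\le X}\max_{(a,q)=1}|\pi(x;q,a)-\li(x)/\phi(q)|$.
For fixed $A_1,A_2\ge1$,
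\begin{equation*}
 \sum_{q\le X^{1/3}}A_1^{\omega(q)}E^*(X,q)\ll_{A_1,A_2} X(\log X)^{-A_2}.
\end{equation*}
\end{lemma}

For a real function $\Phi$ on $[0,\infty)^k$, put
\begin{equation*}
 I(\Phi)=\int\Phi^2,\qquad
 J_i(\Phi)=\int\Big(\int\Phi\,dt_i\Big)^2\prod_{j\ne i}dt_j.
\end{equation*}

\begin{lemma}[{Maynard \cite[Proposition 4.3]{May}}]\label{L:Maynard}
If $k$ is sufficiently large, there is a Riemann integrable function $\Phi$,
supported where $t_1+\dots+t_k\le1$, such that
\begin{equation*}
 \sum_{i=1}^kJ_i(\Phi)>(\log k-2\log\log k-2)I(\Phi)>0.
\end{equation*}
\end{lemma}

\begin{lemma}[{Bombieri and Pila \cite{BP}, Pila \cite{Pila}}]\label{L:Pila}
A fixed geometrically irreducible curve of degree at least $2$ in affine
$3$-space has $O(X^{1/2+\epsilon})$ integer points of size at most $X$.
\end{lemma}

\section{Proof of Theorem \ref{T:4}}

We treat the class of each $Q=Q_j$ separately. A negative definite class
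contributes nothing, and for it we put $\kappa_j=0$. For any other class there
is a smooth function $\Omega\ge0$ on $\R^2\setminus\{0\}$, homogeneous of
degree $0$, such that $Q(\bu)\gg|\bu|^2$ on its support and
\begin{equation*}
 \sum_{A\in\Aut(Q)}\Omega(A\bu)=1\qquad\text{whenever }Q(\bu)>0.
\end{equation*}
If $d<0$ we take $\Omega$ to be constant. If $d>0$, then $\Aut(Q)$ acts
properly discontinuously, with compact quotient, on the directions in which $Q$
is positive, and we use a partition of unity as in \cite{Toth}.

Let $\bu,\bv$ be the columns of $\gamma$. The first two coefficients of
$Q\circ\gamma$ are $Q(\bu)$ and $Q(\bu,\bv)$, where $Q(\cdot,\cdot)$ is the
associated bilinear form. Since $|\SL_2(\Z/q\Z)|\le q^3$, it is enough to prove
that for each $\gamma_0\in\SL_2(\Z/q\Z)$,
\begin{equation}\label{E:coset}
 \sum_{\gamma\equiv\gamma_0\ (q)}\Omega(\bu)\,
 G\Big(\frac{Q(\bu)}X,\frac{Q(\bu,\bv)}X\Big)
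 =\frac{\kappa X\cM(G)}{|\SL_2(\Z/q\Z)|}+O\big(\|G\|qX^{4/5}\big),
\end{equation}
with $\kappa\ge0$ depending only on $Q$ and $\Omega$. We may assume that
$\|G\|=1$. We split $\Omega$ into two smooth homogeneous pieces, supported where
$|u_1|\gg|\bu|$ and where $|u_2|\gg|\bu|$. The two are handled alike, so we
assume that $|u_1|\asymp\sqrt X$ in \eqref{E:coset}.

From $u_1v_2-u_2v_1=1$ we get $\bv=(v_1/u_1)\bu+(0,1/u_1)$. Hence
$Q(\bu,\bv)=(v_1/u_1)Q(\bu)+O(1)$. Only $O(X)$ matrices are involved, so
discarding the term $O(1)$ changes the sum by $O(1)$.

Let $\bu^0,\bv^0$ be the columns of $\gamma_0$. For a primitive vector
$\bu\equiv\bu^0\pmod q$, the possible $\bv$ form a single coset of $q\Z\bu$.
Put
\begin{equation}\label{E:Gtilde}
 \tilde G(x,\vartheta)=\int G(x,x\tau)e(-\vartheta\tau)\,d\tau.
\end{equation}
Poisson summation over the coset turns our sum into
\begin{equation}\label{E:Poisson4}
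 \frac1q\sum_{h\in\Z}\ \sum_{\substack{\bu\equiv\bu^0\ (q)\\ \bu\text{ primitive}}}
 \Omega(\bu)\,\tilde G\Big(\frac{Q(\bu)}X,\frac hq\Big)e\Big(\frac{hv_1}{qu_1}\Big).
\end{equation}
Both $\tilde G$ and $\partial\tilde G/\partial x$ are
$O((1+|\vartheta|)^{-2})$.

In the term $h=0$ we detect primitivity with the M\"obius function, and we
compare the resulting lattice sums with integrals. This gives
\begin{equation*}
 \frac1{q^3}\prod_{\ell\nmid q}\Big(1-\frac1{\ell^2}\Big)
 \int_{\R^2}\Omega(\bu)\,\tilde G\Big(\frac{Q(\bu)}X,0\Big)d\bu
 +O(X^{1/2+\epsilon}).
\end{equation*}
The factor before the integral is $6\pi^{-2}|\SL_2(\Z/q\Z)|^{-1}$. In polar
coordinates, the integral is a constant multiple of
$X\int\tilde G(x,0)\,dx=X\cM(G)$. This is the main term in \eqref{E:coset}.

Now let $h\ne0$, and fix $u_1$. Write $|u_1|=sn$, where $(n,q)=1$ and every
prime factor of $s$ divides $q$. The class of $v_1$ modulo $qu_1$ is determined
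by
\begin{equation*}
 v_1\equiv v_1^0\pmod q,\qquad u_2v_1\equiv u_1v_2^0-1\pmod{qu_1}.
\end{equation*}
Thus $v_1\equiv-\bar u_2\pmod n$, while $v_1$ modulo $qs$ depends only on $u_2$
modulo $qs$. There are at most $s$ relevant classes of $u_2$ modulo $qs$. In
each of them, the sum of $e(hv_1/qu_1)$ over an interval of length $O(\sqrt X)$
is an incomplete Kloosterman sum modulo $n$ with $O(n)$ terms. By completion
and Weil's bound, it is $O(|h|^{1/2}n^{1/2}X^\epsilon)$. After partial summation
in $u_2$, the terms with the given $u_1$ therefore contribute
\begin{equation*}
 \ll(1+|h|/q)^{-2}|h|^{1/2}s^{1/2}X^{1/4+\epsilon}
\end{equation*}
to the inner sum in \eqref{E:Poisson4}. We have
\begin{equation*}
 \sum_{u_1}s^{1/2}\ll\sqrt X\prod_{\ell\mid q}(1-\ell^{-1/2})^{-1}\ll(qX)^{1/2},
 \qquad
 \frac1q\sum_{h\neq0}\frac{|h|^{1/2}}{(1+|h|/q)^2}\ll q^{1/2}.
\end{equation*}
The terms with $h\ne0$ thus contribute $O(qX^{3/4+\epsilon})$ in all. This
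proves \eqref{E:coset}, and with it Theorem \ref{T:4}.

\section{Proof of Theorem \ref{T:5}}

We may assume that $\|G\|=1$. Write $\Psi(f)=G_N(f)\Xi(f)P_r(f;\lambda)$, so
that $\Psi(f)\ll N^\epsilon$, and let $\Sigma$ be the sum to be estimated. Put
\begin{equation*}
 T=r^{1/40},\qquad\Delta=r^{-\eta}.
\end{equation*}
Then $T^2\le N^{1/12}$ and $\Delta T\ge1$. On the support of $\Psi$ we have
$a\asymp N$, and $\tau=b/a$ lies in $(-C_1,C_1)$ for some fixed integer $C_1$.

Our first step is to write each form in terms of a smaller form and a matrix of
size about $T$. Consider the Farey fractions in $[-C_1,C_1]$ with denominators
at most $T$. If $\alpha/\beta<\alpha'/\beta'$ are neighbours, then
$\beta+\beta'>T$ and
\begin{equation*}
 g=\begin{pmatrix}-\alpha&-\alpha'\\ \beta&\beta'\end{pmatrix}\in\SL_2(\Z).
\end{equation*}
There are $O(T^2)$ such matrices, and each bottom row occurs $O(1)$ times. Since
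$f(x,y)=a(x+\tau y)^2-dy^2/a$, the form $f'=f\circ g=[a',b',c']$ has
coefficients
\begin{equation}\label{E:coeffs}
\begin{gathered}
 a'=a(\beta\tau-\alpha)^2-\frac{d\beta^2}a,\qquad
 c'=a(\beta'\tau-\alpha')^2-\frac{d\beta'^2}a,\\
 b'=a(\beta\tau-\alpha)(\beta'\tau-\alpha')-\frac{d\beta\beta'}a.
\end{gathered}
\end{equation}
For large $N$ we have $|d|\beta\beta'/a<1$. As $b'$ is an integer, it follows
that if $b'\ne0$, then $(\beta\tau-\alpha)(\beta'\tau-\alpha')$ is non-zero and
has the sign of $b'$. In that case $b'<0$ precisely when
$\alpha/\beta<\tau<\alpha'/\beta'$. Only $O(1)$ forms in $\cV$ have middle
coefficient $0$. Hence every $f$ in the support of $\Psi$ has $b'<0$ for at most
one $g$, and all but $O(T^2)$ of them have $b'<0$ for exactly one $g$. Therefore
\begin{equation}\label{E:factor}
 \Sigma=\sum_g\sum_{\substack{f'\in\cV\\ b'<0}}\Psi(f'\circ g^{-1})
 +O(T^2N^\epsilon).
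\end{equation}

In a non-zero term of \eqref{E:factor} we have $|\beta\tau-\alpha|<1/\beta'$ and
$|\beta'\tau-\alpha'|<1/\beta$. By \eqref{E:coeffs},
\begin{equation}\label{E:sizes}
 a'\ll N/\beta'^2,\qquad b'\ll N/(\beta\beta'),\qquad c'\ll N/\beta^2.
\end{equation}
By Lemma \ref{L:basic}, a given $g$ contributes
$O(N^{1+\epsilon}/(\beta\beta'))$. There are $O(n)$ matrices with
$\min(\beta,\beta')=n$, and for these $\beta\beta'>nT/2$. The matrices with
$\min(\beta,\beta')<\Delta T$ thus contribute $O(\Delta N^{1+\epsilon})$. Let
$\cG$ be the set of the remaining matrices. For $g\in\cG$, \eqref{E:sizes} allows
us to restrict the inner sum in \eqref{E:factor} to
\begin{equation*}
 |f'|\le M,\qquad M=C_2N(\Delta T)^{-2},
\end{equation*}
where $C_2\ge1$ is a constant.

Next we separate $g$ from $f'$ in the weight. Divide the forms $f'\in\cV$ with
$b'<0$ and $|f'|\le M$ into $O(q^3\Delta^{-15})$ cells. Each cell is to lie in
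one residue class modulo $q$ and in one cube of side $\Delta^5M$. The
coefficients of $f'\circ g^{-1}$ are linear combinations of those of $f'$, with
multipliers $O(T^2)$. Within a cell they therefore vary by
$O(\Delta^5MT^2)=O(\Delta^3N)$. So on each cell
\begin{equation*}
 G_N(f'\circ g^{-1})\,\Xi(f'\circ g^{-1})=w_g+O(\Delta^3),
\end{equation*}
where $w_g$ depends only on $g$ and the cell, and $|w_g|\le1$. The terms
$O(\Delta^3)$ contribute $O(\Delta^3T^2MN^\epsilon)=O(\Delta N^{1+\epsilon})$ in
total.

With $K$ as in \eqref{E:Kdef}, $P_r(f;\lambda)$ is the sum of $K$ over the zeros
of $f$ in $\PP^1(\Z/r\Z)$. The zeros of $f'\circ g^{-1}$ are the points $gz$,
where $z$ runs over the zeros of $f'$. Consequently
\begin{equation}\label{E:preHolder}
 \Sigma\ll\Delta N^{1+\epsilon}+q^3\Delta^{-15}\max_{|w_g|\le1}
 \sum_z\mathcal N(z)\Big|\sum_{g\in\cG}w_gK(gz)\Big|,
\end{equation}
where $\mathcal N(z)$ is as in Lemma \ref{L:collision}.

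By H\"older's inequality, the sum over $z$ is at most
\begin{equation*}
 \Big(\sum_z\mathcal N(z)\Big)^{9/10}\Big(\sum_z\mathcal N(z)^2\Big)^{1/20}
 \Big(\sum_z\Big|\sum_{g\in\cG}w_gK(gz)\Big|^{20}\Big)^{1/20}.
\end{equation*}
Since $T^{20}=r^{1/2}$, Lemmas \ref{L:collision} and \ref{L:moment} show that
this is
\begin{equation*}
 \ll N^\epsilon M^{9/10}\Big(M+\frac{M^2}r\Big)^{1/20}(rT^{20})^{1/20}
 =N^\epsilon MT\Big(1+\frac rM\Big)^{1/20}.
\end{equation*}
The hypothesis $N\ge r^{3/5}$ gives $r/M\le rT^2/N\le r^{9/20}$. Also
$MT\ll N\Delta^{-2}r^{-1/40}$. The sum over $z$ is therefore
$O(N^{1+\epsilon}\Delta^{-2}r^{-1/400})$. Since
$\Delta^{-17}r^{-1/400}\le\Delta$, Theorem \ref{T:5} follows from
\eqref{E:preHolder}.

\section{Proof of Theorem \ref{T:6}}

For $n\equiv a_0\pmod q$ define
\begin{equation*}
 \cW_h(n)=\sum_{\substack{\beta\bmod qn\\ \beta\equiv b_0\ (q),\ \beta^2\equiv d\ (n)}}
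 e\Big(\frac{h\beta}{qn}\Big),
\end{equation*}
and put $\cW_h(n)=0$ for all other $n$. Then $|\cW_h(n)|\le\rho(n)$. We apply
Poisson summation to $b$ in each class modulo $qp$. In the notation
\eqref{E:Gtilde}, the sum in Theorem \ref{T:6} becomes
\begin{equation*}
 \frac1q\sum_{h\in\Z}\sum_p\tilde G\Big(\frac pX,\frac hq\Big)\cW_h(p).
\end{equation*}
The term $h=0$ is the stated main term. We shall prove that, for $h\ne0$,
\begin{equation}\label{E:Weyl}
 \sum_n\Lambda(n)g(n/X)\cW_h(n)\ll\|g\|(q|h|)^4X^{1-\delta}.
\end{equation}
Here $g$ is a smooth function supported in a fixed compact subset of
$(0,\infty)$, and $\|g\|$ is the largest supremum norm of its derivatives of
order at most $3$. This suffices. Indeed, we may take
$g(x)=\tilde G(x,h/q)/\log(xX)$, for which $\|g\|\ll(1+|h|/q)^{-6}$. The higher
prime powers contribute $O(\|g\|X^{1/2+\epsilon})$, and summation over $h$ gives
the error term $O(q^8X^{1-\delta})$.

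Fix $h\ne0$, write $\cW=\cW_h$, and assume that $\|g\|=1$. We first express
$\cW(ra)$ in terms of the forms with first coefficient $a$. We may assume that
$(r,q)=1$, since otherwise $\cW(ra)=0$. Sort the numbers $\beta$ according to
their classes modulo $a$, and use \eqref{E:psi} to weight the representatives
$b$ of each class. If $f=[a,b,c]\in\cV$ and $\beta=b+ay$, then
$\beta^2-d=af(y,1)$. So $y$ runs over the classes modulo $qr$ with
$b+ay\equiv b_0\pmod q$ and $f(y,1)\equiv0\pmod r$. By the Chinese Remainder
Theorem,
\begin{equation}\label{E:Wra}
 \cW(ra)=\sum_{b,c:\ f=[a,b,c]\in\cV}\psi\Big(\frac ba\Big)U_r(f),\qquad
 U_r(f)=e\Big(\frac{hb}{qra}\Big)\Xi_r(f)P_r(f;h\bar q).
\end{equation}
Here $\Xi_r(f)=e(h\bar a_0(b_0-b)/q)$ if $ra\equiv a_0\pmod q$, and
$\Xi_r(f)=0$ otherwise. The same substitution shows that
$|P_r(f;\lambda)|\le\rho(ra)$ for every $r$ and $\lambda$.

Theorem \ref{T:5} requires a squarefree modulus. For a positive integer $s$, let
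$s^\flat$ be the product of the primes $\ell\nmid2dh$ that divide $s$ exactly
once, and put $s^\sharp=s/s^\flat$. The sum of $n^{-2/3}$ over all possible
values $n$ of $s^\sharp$ is $\ll\prod_{\ell\mid2dh}(1+\ell^{-2/3})\ll|h|$. Put
$Y=X^{\eta/1000}$. It follows that
\begin{equation}\label{E:sharp}
 \#\{s\le S:\ s^\sharp>Y\}\ll|h|SY^{-1/3}.
\end{equation}
We shall also use the relation
\begin{equation}\label{E:twisted}
 P_{r'r''}(f;\lambda)=P_{r'}(f;\lambda\overline{r''})\,P_{r''}(f;\lambda\overline{r'})
 \qquad\text{for }(r',r'')=1.
\end{equation}

Let $U=X^{1/20}$ and $V=X^{11/20}$. On the integers greater than $V$, Vaughan's
identity \cite[Section 13.4]{IK} reads
\begin{equation*}
 \Lambda=\mu_{\le U}*\log-\mu_{\le U}*\Lambda_{\le V}*1+(\mu_{>U}*1)*\Lambda_{>V}.
\end{equation*}
In the first term we write $\log n=\log(X/r)+\log(rn/X)$ and absorb the second
logarithm into $g$. Apart from factors $X^\epsilon$, it is then enough to
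estimate
\begin{equation*}
 \Sigma_1=\sum_{r\le X^{3/5}}\Big|\sum_ng\Big(\frac{rn}X\Big)\cW(rn)\Big|,\qquad
 \Sigma_2=\sum_aB_a\sum_{R<r\le2R}A_r\,g\Big(\frac{ra}X\Big)\cW(ra),
\end{equation*}
where $|A_r|,|B_a|\le1$ and $X^{1/20}\le R\ll X^{9/20}$. Only $r$ coprime to $q$
need be considered.

{\it Estimation of $\Sigma_1$}. Suppose first that $r\le X^{1/100}$. We apply
\eqref{E:Wra} with $1$ in place of $r$ and with $a=rn$. The inner sum takes the
form considered in Theorem \ref{T:4}, with test function and periodic function
\begin{equation*}
 G^*(x,y)=g(x)\,\psi\Big(\frac yx\Big)e\Big(\frac{hy}{qx}\Big),\qquad
 \Xi(f)=\Xi_1(f)\,1_{r\mid a}.
\end{equation*}
The period is $qr$, and $\|G^*\|\ll|h|^3$. We claim that the main term vanishes.
If $q\mid h$, then $\cM(G^*)=0$ by \eqref{E:psi}. If $q\nmid h$, replace $\gamma$
by $\gamma\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. This
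changes $(a,b)$ to $(a,b+a)$ and multiplies $\Xi$ by $e(-h/q)\ne1$, so the sum
over $\gamma$ is $0$. These values of $r$ therefore contribute
$O(|h|^3q^4X^{17/20})$ to $\Sigma_1$.

Now suppose that $X^{1/100}<r\le X^{3/5}$, and put $N=X/r$, so that
$r\le N^{3/2}$. By \eqref{E:sharp} and the trivial bound, the $r$ with
$r^\sharp>Y$ contribute $O(|h|X^{1+\epsilon}Y^{-1/3})$. For the other $r$ we use
\eqref{E:Wra} with $a=n$. By \eqref{E:twisted}, $\Xi_r(f)P_r(f;h\bar q)$ is
$P_{r^\flat}(f;\lambda)$ times a function of period $qr^\sharp$, where
$(\lambda,r^\flat)=1$. That function is $O(X^\epsilon)$ on the forms that occur,
and we may truncate it elsewhere. The remaining factors make up a test function
of $(a/N,b/N)$ with norm $O(|h|^3)$. By Theorem \ref{T:5}, the inner sum is
\begin{equation}\label{E:good}
 \ll|h|^3(qY)^3NX^\epsilon\big(X^{1/100}/Y\big)^{-\eta}
 \ll(q|h|)^3NX^\epsilon Y^{-1}.
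\end{equation}
Summing over $r$, we conclude that
\begin{equation}\label{E:Sigma1}
 \Sigma_1\ll(q|h|)^4X^{1+\epsilon}Y^{-1/3}.
\end{equation}

{\it Estimation of $\Sigma_2$}. Put $N=X/R$. We insert \eqref{E:Wra} and apply
Cauchy's inequality to the sum over $f$, which has $O(N^{1+\epsilon})$ terms.
This gives
\begin{equation*}
 |\Sigma_2|^2\ll N^{1+\epsilon}\sum_{R<r_1,r_2\le2R}
 \Big|\sum_{f\in\cV}\psi\Big(\frac ba\Big)g\Big(\frac{r_1a}X\Big)
 \overline{g\Big(\frac{r_2a}X\Big)}U_{r_1}(f)\overline{U_{r_2}(f)}\Big|.
\end{equation*}
Let $s=r_1r_2$. By \eqref{E:sharp} and the divisor bound, there are
$O(|h|R^2X^\epsilon Y^{-1/3})$ pairs with $s^\sharp>Y$. For these we bound the
inner sum by $O(NX^\epsilon)$.

Suppose that $s^\sharp\le Y$. Each prime factor of $s^\flat$ divides exactly one
of $r_1$ and $r_2$, and divides it only once. By \eqref{E:twisted},
$P_{r_1}(f;h\bar q)\overline{P_{r_2}(f;h\bar q)}$ is $P_{s^\flat}(f;\lambda)$
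times a function of period $s^\sharp$ and size $O(X^\epsilon)$, where
$(\lambda,s^\flat)=1$. We have $s^\flat\ge X^{1/10}/Y$. We also have
$s^\flat\le N^{5/3}$ for large $X$, because $s\ll X^{9/10}$ and
$N^{5/3}\gg X^{11/12}$. Theorem \ref{T:5} applies, and the inner sum again
satisfies the bound \eqref{E:good}. Hence
\begin{equation}\label{E:Sigma2}
 |\Sigma_2|^2\ll(q|h|)^3X^{2+\epsilon}Y^{-1/3}.
\end{equation}

Since $\eta/6000>\delta$, the estimates \eqref{E:Sigma1} and \eqref{E:Sigma2}
imply \eqref{E:Weyl}. This proves Theorem \ref{T:6}.

\section{Proofs of Theorems \ref{T:1} through \ref{T:3}}

We start with Theorem \ref{T:3}. Write $\cH=\{h_1,\dots,h_k\}$ and
$L_i(f)=f(h_i,1)$. The substitution $f_i(x,y)=f(h_ix-y,x)$ permutes $\cV$, and
\begin{equation}\label{E:fi}
 f_i=[L_i(f),\,-(ah_i+b),\,a],\qquad L_j(f)=f_i(1,h_i-h_j).
\end{equation}

Put $\theta=\delta/30$. If $k\ge e^{Cm}$ with $C$ large enough, then rescaling
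the function in Lemma \ref{L:Maynard} gives a function $\Phi$, supported where
$t_1+\dots+t_k\le\theta$, with
\begin{equation}\label{E:ratio}
 \sum_{i=1}^kJ_i(\Phi)>mI(\Phi)>0.
\end{equation}
The functionals $I$ and $J_i$ are continuous on $L^2$ of this simplex. Products
of smooth functions of one variable, supported in boxes inside the simplex, span
a dense subspace. We may therefore assume that $\Phi$ is a finite sum
\begin{equation*}
 \Phi(t_1,\dots,t_k)=\sum_\alpha\prod_{j=1}^kF_{\alpha,j}'(t_j),
\end{equation*}
where the $F_{\alpha,j}$ are real, smooth and compactly supported on
$[0,\infty)$, and each product $\prod_jF_{\alpha,j}(t_j)$ vanishes unless
$t_1+\dots+t_k\le\theta$.

Let $D_0$ exceed $2|d|$ and all the differences $|h_i-h_j|$, and define $W$ and
$B$ by \eqref{E:WB}. From now on the implied constants may also depend on $\cH$,
$D_0$ and the $F_{\alpha,j}$. For each $\ell\mid W$, the form $[1,0,-d]$ has at
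most two zeros on $\PP^1(\F_\ell)$. Since $\cH$ is admissible, at least two
points of $\PP^1(\F_\ell)$ differ from all the $(h_i:1)$. The group
$\SL_2(\F_\ell)$ is doubly transitive on $\PP^1(\F_\ell)$, and $\SL_2(\Z)$ maps
onto $\prod_{\ell\mid W}\SL_2(\F_\ell)$. So there is a form $f^0$ equivalent to
$[1,0,-d]$ such that every $L_i(f^0)$ is coprime to $W$. By \eqref{E:fi}, $d$ is
a square modulo $L_i(f^0)$. Moreover $L_i(f^0)>0$ if $d<0$, and $\chi$ is even
if $d>0$. Hence
\begin{equation}\label{E:chi}
 \chi(L_i(f^0))=1\qquad(1\le i\le k).
\end{equation}

Fix a non-zero test function $G\ge0$ such that $y+h_ix>0$ on its support for
every $i$. We define
\begin{equation*}
 \nu(f)=G_X(f)\,1_{f\equiv f^0\ (W)}\Bigg(\sum_\alpha\prod_{j=1}^k\
 \sum_{n_j\mid L_j(f)}\mu(n_j)F_{\alpha,j}\Big(\frac{\log n_j}{\log X}\Big)\Bigg)^2,
\end{equation*}
and we put
\begin{equation*}
 S_0=\sum_{f\in\cV}\nu(f),\qquad
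 S_i=\sum_{\substack{f\in\cV\\ L_i(f)\text{ prime}}}\nu(f),\qquad
 N_0=\sum_{\substack{f\in\cV\\ f\equiv f^0\ (W)}}G_X(f).
\end{equation*}

{\it Evaluation of $N_0$}. Fix $i$. By \eqref{E:fi}, for large $X$ we have
$G_X(f)=G^{(i)}_X(f_i)$, where
\begin{equation*}
 G^{(i)}(x,y)=G(z,-y-h_iz),\qquad z=\frac{y^2-dX^{-2}}x\qquad(x>0).
\end{equation*}
Although $G^{(i)}$ depends on $X$, it is supported in a fixed compact subset of
$(0,\infty)\times\R$, each of its derivatives is $O(1)$, and
$\cM(G^{(i)})\asymp1$. In particular $L_i(f)\asymp X$ on the support of $\nu$.
Let $a^0,b^0$ be the first two coefficients of $f^0_i$. Since $(a^0,W)=1$, the
congruence $f\equiv f^0\pmod W$ holds exactly when the first two coefficients of
$f_i$ are congruent to $a^0,b^0$.

By Theorem \ref{T:4} there is a constant $\kappa$ such that, for every test
function $G^*$,
\begin{equation*}
 \sum_{\substack{f\in\cV\\ a\equiv a^0,\ b\equiv b^0\ (W)}}G^*_X(f)
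 =\kappa X\cM(G^*)+O(\|G^*\|X^{4/5}).
\end{equation*}
To find $\kappa$, take $G^*(x,y)=g(x)\psi(y/Wx)$. Then $\cM(G^*)=W\int g$, and
the left side is $\sum_{a\equiv a^0\ (W)}\rho(a)g(a/X)$. For a character
$\chi_1$ modulo $W$ we have
\begin{equation*}
 \sum_a\frac{\rho(a)\chi_1(a)}{a^s}=\frac{L(s,\chi_1)L(s,\chi\chi_1)}{L(2s,\chi_1^2)}.
\end{equation*}
This has a pole at $s=1$ only when $\chi_1$ or $\chi\chi_1$ is principal. In both
cases the residue is $\Pi\phi(W)/W$, where
$\Pi=\prod_{\ell>D_0}(1+\chi(\ell)/\ell)$. By \eqref{E:chi} and the
Wiener--Ikehara theorem, $\sum_{a\le x,\ a\equiv a^0\ (W)}\rho(a)\sim2\Pi x/W$.
Thus $\kappa=2\Pi/W^2$, and for each $i$,
\begin{equation}\label{E:N0}
 N_0\sim\frac{2\Pi}{W^2}X\cM(G^{(i)}).
\end{equation}

{\it Evaluation of $S_0$}. Expand the square in $\nu(f)$. We obtain
$O(X^{2\theta+\epsilon})$ pairs of tuples $\bn,\bn'$ of squarefree integers
coprime to $W$. The least common multiple $q'$ of all the entries of such a pair
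is at most $X^{2\theta}$. We apply Theorem \ref{T:4} with $q=Wq'$. The average
over $\SL_2(\Z/q\Z)$ is the product of an average modulo $W$ and averages modulo
the primes $\ell\mid q'$.

Every $Q_j$ has $1+\chi(\ell)$ zeros on $\PP^1(\F_\ell)$, and the points
$(h_i:1)$ are distinct modulo $\ell$. Let $g_\ell(S)$ be the proportion of
$\gamma\in\SL_2(\F_\ell)$ for which $Q_j\circ\gamma$ vanishes at $(h_i:1)$ for
all $i\in S$. By double transitivity,
\begin{equation*}
 g_\ell(S)=\frac{1+\chi(\ell)}{\ell+1}\quad(|S|=1),\qquad
 g_\ell(S)=\frac{1+\chi(\ell)}{\ell(\ell+1)}\quad(|S|=2),
\end{equation*}
and $g_\ell(S)=0$ if $|S|\ge3$. These numbers do not depend on $j$, and they
satisfy \eqref{E:local}. The sum of $G_X(f)$ over the forms
$f\equiv f^0\pmod W$ such that $n_j$ and $n_j'$ divide $L_j(f)$ for every $j$ is
therefore
\begin{equation*}
 N_0\,g(\bn,\bn')+O(q^4X^{4/5}).
\end{equation*}
The error terms add up to $O(X^{4/5+10\theta+\epsilon})$. Lemma \ref{L:sieve}
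gives
\begin{equation}\label{E:S0}
 S_0=\big(\mathfrak c_0I(\Phi)+o(1)\big)N_0B^{-k},
\end{equation}
where $\mathfrak c_0\to1$ as $D_0\to\infty$.

{\it Evaluation of $S_i$}. If $L_i(f)\asymp X$ is prime, then the divisor sum
with index $i$ equals $F_{\alpha,i}(0)=-\int_0^\infty F_{\alpha,i}'$. We expand
the other divisor sums, so that $\bn,\bn'$ are now indexed by $j\ne i$. Define
$q'$ and $q=Wq'$ as before. We take $f_i$ as the variable of summation and write
it as $[a,b,c]$, with $a$ prime. With $t_j=h_i-h_j$, \eqref{E:fi} gives
\begin{equation*}
 aL_j(f)=(a+bt_j)^2-dt_j^2.
\end{equation*}
For $\ell>D_0$, let $g^*_\ell(S)$ be the proportion of pairs
$(a,b)\in\F_\ell^\times\times\F_\ell$ for which the right side vanishes for all
$j\in S$. The $t_j$ are distinct and non-zero modulo $\ell$. Hence
$g_\ell^*(\{j\})=(1+\chi(\ell))/\ell$, while at most four pairs satisfy two of
the conditions. So \eqref{E:local} holds for $g_\ell^*$ as well.

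The conditions on $(a,b)$ define $q'\phi(q')g^*(\bn,\bn')$ classes modulo $q$,
and this number is at most $A_1^{\omega(q')}q'$ for an absolute constant $A_1$.
We apply Theorem \ref{T:6} to each class, with the test function $G^{(i)}$. By
\eqref{E:chi}, $1+\chi(p)=2$ throughout. By partial summation, each class
contributes
\begin{equation*}
 \frac{2X}{q\phi(q)}\iint G^{(i)}(x,y)\frac{dx\,dy}{x\log(xX)}
 +O\Big(\frac{E^*(C_3X,q)}q+q^8X^{1-\delta}\Big),
\end{equation*}
where $C_3$ is a constant. The sum over the classes is
\begin{equation*}
 N_i\,g^*(\bn,\bn')+O\big(A_1^{\omega(q')}E^*(C_3X,q)+q^{10}X^{1-\delta}\big),
\end{equation*}
where $N_i$ does not depend on $\bn,\bn'$. By \eqref{E:N0},
\begin{equation*}
 N_i\sim\frac{2X\cM(G^{(i)})}{W\phi(W)\log X}\sim\frac{N_0}{\Pi B}.
\end{equation*}
Each $q'$ arises from at most $4^{k\omega(q')}$ pairs $\bn,\bn'$. By Lemma
\ref{L:BV}, the first error term contributes $O(X(\log X)^{-k-1})$. The second
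contributes $O(X^{1-\delta+22\theta+\epsilon})$, which is smaller. Lemma
\ref{L:sieve} with $n=k-1$ now gives
\begin{equation}\label{E:Si}
 S_i=\big(\mathfrak c_i\Pi^{-1}J_i(\Phi)+o(1)\big)N_0B^{-k},
\end{equation}
where $\mathfrak c_i\Pi^{-1}\to1$ as $D_0\to\infty$.

We fix $D_0$ sufficiently large. By \eqref{E:ratio}, \eqref{E:S0} and
\eqref{E:Si}, the sum in \eqref{E:positivity} is
\begin{equation*}
 \sum_{i=1}^kS_i-(m-1)S_0\gg\frac X{(\log X)^k}.
\end{equation*}
A form contributes positively only if at least $m$ of the $L_i(f)$ are prime,
and its contribution is then $O(X^\epsilon)$. Hence there are
$\gg X^{1-\epsilon}$ such forms, all with $|f|\ll X$. The primes are distinct,
because
\begin{equation*}
 L_i(f)-L_j(f)=(h_i-h_j)\big((ah_i+b)+(ah_j+b)\big)\ne0
\end{equation*}
on the support of $\nu$. After rescaling $X$ and adjusting $\epsilon$, we have
the first part of Theorem \ref{T:3}.

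For the second part we note that the surface $b^2-ac=d$ contains no rational
line. Indeed, the direction of such a line is a rational form of discriminant
$0$. After a substitution in $\SL_2(\Q)$, it is a multiple of $x^2$. Then $c=0$
along the line, so that $d=b^2$, which is false. A proper closed subset of the
surface is a finite union of points and irreducible curves. Each line among
these curves has at most one rational point. By Lemma \ref{L:Pila}, the subset
contains $O(X^{1/2+\epsilon})$ forms with $|f|\le X$. The sets of forms attached
to the $m$-element subsets of $\cH$ therefore cannot all lie in proper closed
subsets. This proves Theorem \ref{T:3}.

We turn to Theorem \ref{T:2}. Call a triple $h_1<h_2<h_3$ \emph{good} if the
forms with $f(h_1,1)$, $f(h_2,1)$, $f(h_3,1)$ all prime are Zariski dense. Denote
these three values by $x,y,z$, and put $u=h_2-h_1$, $v=h_3-h_2$ and $w=u+v$. The
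vectors $\mathbf e=v(h_1,1)$ and $\mathbf e'=u(h_3,1)$ have sum $w(h_2,1)$ and
determinant $-uvw$. Hence
\begin{equation*}
 f(\mathbf e)=v^2x,\qquad f(\mathbf e')=u^2z,\qquad
 2f(\mathbf e,\mathbf e')=w^2y-v^2x-u^2z.
\end{equation*}
The identity
$f(\mathbf e,\mathbf e')^2-f(\mathbf e)f(\mathbf e')=(b^2-ac)\det(\mathbf e,\mathbf e')^2$
now shows that $F_{u,v}(x,y,z)=b^2-ac$. The linear map $(a,b,c)\mapsto(x,y,z)$ is
invertible. So for a good triple, the prime points are Zariski dense in the
surface $F_{u,v}=d$.

We count good triples as in \cite{May}. Let $k=\lceil e^{3C}\rceil$ and
$P=\prod_{\ell\le k}\ell$, and take $C_0=kP$. There are $n=\lfloor T/P\rfloor\ge k$
multiples of $P$ in $[1,T]$. Any $k$ of them form an admissible set, and so they
contain a good triple. The number of good triples is therefore at least
\begin{equation*}
 \binom nk\Big/\binom{n-3}{k-3}=\binom n3\Big/\binom k3.
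\end{equation*}
Each pair $(u,v)$ comes from at most $n$ triples. Since $k$ and $P$ are absolute
constants, Theorem \ref{T:2} follows.

Finally we prove Theorem \ref{T:1}. An isotropic ternary form is equivalent over
$\Q$ to a multiple of $b^2-ac$. After rescaling the variables, the surface $F=t$
becomes $b^2-ac=d$ with $d$ a squarefree integer. If $d\ne1$, the case $m=3$ of
Theorem \ref{T:3} gives the result.

If $d=1$, the surface contains the lines
\begin{equation*}
 [a,b,c]=[n,\ nv+1,\ nv^2+2v],
\end{equation*}
where $v$ is fixed and $n$ varies. We use the Maynard--Tao theorem in the
following form \cite{May2}. There is a $k$ such that if $k$ distinct linear
polynomials have positive integer coefficients, and their product has no fixed
prime divisor, then at least three of them are prime at infinitely many integers.
Put $P=k!$ and $L_i=Pia+b+Pi^2c$ for $1\le i\le k$. Any three of the $L_i$ are
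linearly independent. On the line with parameter $v$,
\begin{equation*}
 L_i=A_in+B_i,\qquad A_i=Pi^2v^2+v+Pi,\qquad B_i=2Pi^2v+1,
\end{equation*}
and $4Pi^2A_i-B_i^2=4P^2i^3-1$. Let $v$ be a positive multiple of
$P\prod_i(4P^2i^3-1)$. Then $(A_i,B_i)=1$ and $L_i\equiv1\pmod P$, so the product
of the $L_i$ has no fixed prime divisor. On each of these lines, some three of
the $L_i$ are therefore simultaneously prime at infinitely many points. One
triple serves for infinitely many of the lines, and the corresponding points are
Zariski dense. Taking that triple as coordinates completes the proof of Theorem
\ref{T:1}.

\end{document}
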